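\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\Q{\overline{\mathbb Q}_\ell}
\def\Fq{{\mathbb F}_q}
\def\B{{\mathcal B}}
\def\C{{\mathcal C}}
\def\D{{\mathcal D}}
\def\HH{{\mathcal H}}
\def\K{{\mathcal K}}
\def\M{{\mathcal M}}
\def\N{{\mathcal N}}
\def\W{{\mathcal W}}
\def\X{{\mathcal X}}
\def\bc{{\bf c}}
\def\one{{\bf 1}}
\def\DD{{\mathbb D}}
\def\pH{{}^p\!H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Coh}{Coh}

\begin{document}
\title[Multiplicities in finite spherical spaces]
{On multiplicities in finite spherical spaces and orbits in the flag variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over $\Fq$, and let $X$ be a $G$-variety with finitely many Borel orbits, for instance a symmetric space. We give a formula for the multiplicity of every irreducible character of $G(\Fq)$ in the permutation character on $X(\Fq)$. The formula has one term for each Frobenius-stable cell of Borel orbits with local systems. For the unipotent characters of a classical group it becomes a counting rule: characters and cells both determine subsets of the Weyl group, and the multiplicity of a character is the number of cells whose subset contains its own.
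\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a connected reductive group over $\overline{\mathbb F}_q$, defined over $\Fq$, with Frobenius map $F$, Weyl group $W$ and flag variety $\B$. Let $X$ be a $G$-variety, defined over $\Fq$, on which a Borel subgroup has finitely many orbits. The main example is $X=G/K$ for a symmetric subgroup $K$. Its Borel orbits correspond to the $K$-orbits in $\B$, whose combinatorics is developed in \cite{RS, EL}.

For an irreducible representation $\rho$ of $G^F$ over $\Q$, where $\ell\nmid q$, put
\[
m_X(\rho)=\dim\Hom_{G^F}(\rho,\Q[X^F]).
\]
If $X=G/K$ with $K$ connected, this is the dimension of the space of $K^F$-fixed vectors in $\rho$. We are concerned with the problem of computing $m_X(\rho)$ from the Borel orbits in $X$.

For symmetric spaces, Lusztig \cite{L90} computed the inner products of $\Q[X^F]$ with the Deligne--Lusztig virtual characters. For $GL_n$ these span the class functions, and Henderson \cite{H} derived the multiplicities (see also \cite{BKS}). For most groups they span a proper subspace. Individual multiplicities were obtained for particular spaces, notably by Lusztig for $G({\mathbb F}_{q^2})/G(\Fq)$ \cite{L00} and by Zhang for the unipotent part of $Sp_{4n}(\Fq)/Sp_{2n}({\mathbb F}_{q^2})$ \cite{Z}. Bounds for spherical spaces are studied in \cite{AA}. We know of no earlier formula that covers all characters and all symmetric spaces.

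Our main result (Theorem \ref{th-main}) is such a formula, with no restriction on $G$, $X$, $\rho$ or $q$. For unipotent characters of split groups it takes a concrete form in terms of Lusztig's finite groups $\Gamma$ (Theorem \ref{th-gamma}). For unipotent characters of classical groups, and for many other series, it reduces to inclusions between finite sets (Theorem \ref{th-classical}). In particular, the unipotent part of a finite classical symmetric space, cuspidal characters included, can be read off from the Lusztig--Vogan module \cite{LV} and the permutation that $F$ induces on its canonical basis. We do not obtain such a combinatorial reduction when $\Gamma$ is non-abelian, or for every non-unipotent series.

Several ideas in the proof come from earlier work. Lusztig described the irreducible representations of $G^F$ by categorical centres \cite{L15, L17}, following a similar description of character sheaves \cite{BFO12}; see also \cite{LY}. We reprove his theorem in the form we need. The principle that a trace of Frobenius on sheaves gives functions on rational points is developed in \cite{GKRV}. The Lusztig--Vogan module is treated as a module category in \cite{LR}. Truncations of module categories over Soergel bimodules are studied in \cite{MMMTZ}, and $\S$\ref{sec-module} is a geometric counterpart of part of that work. The use of hard Lefschetz for cell categories goes back to \cite{EW}. The new step is the comparison of $\Q[X^F]$ with the trace of Frobenius on the truncated module categories, in $\S$\ref{sec-trace} and $\S$\ref{sec-proof}.

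The results are stated in $\S$\ref{sec-results}, and the necessary background is collected in $\S$\ref{sec-review}. The explicit formulas are derived in $\S$\ref{sec-explicit}, and $\S$\ref{sec-examples} contains two examples.

\section{Statements of results}\label{sec-results}

\subsection{Cells}
Fix an integer $n\geq1$ prime to $q$. In $\S$\ref{subsec-hecke} we recall a monoidal category $(\HH,*)$ of semisimple complexes and a module category $\M$ over it. Their simple objects, up to shift, form finite sets $\W$ and $\D$.

For $n=1$, the set $\W=\{L_w:w\in W\}$ consists of the intersection complexes of the $G$-orbit closures in $\B\times\B$. The set $\D$ is then indexed by the Borel orbits in $X$ with an irreducible equivariant local system. For larger $n$ one allows monodromy of order dividing $n$ along the maximal torus.

A {\it constituent} of a semisimple complex is a simple object of which some shift is a direct summand. Write $Y\leq Y'$ in $\D$ if $Y'$ is a constituent of some $M*Y$. Write $L\leq L'$ in $\W$ if $L'$ is a constituent of some $M*L*M'$. The equivalence classes of these preorders are the {\it cells} of $\D$ and the {\it two-sided cells} of $\W$.

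A two-sided cell $\bc$ has an $a$-value $a=a(\bc)$, and the objects $L[-a]$, $L\in\bc$, are the simple objects of Lusztig's multifusion category $(\C_\bc,\otimes)$. We show in $\S$\ref{sec-module} that each cell $C\subset\D$ lies over one two-sided cell $\bc$ and is the set of simple objects of an indecomposable semisimple $\C_\bc$-module category.

\subsection{Traces}\label{subsec-traces}
Let $\bc$ be $F$-stable. An {\it $F$-trace} on $\C_\bc$ is a linear functor $\tau$ to finite-dimensional vector spaces with natural isomorphisms
\[
\tau(F^*N\otimes M)\cong\tau(M\otimes N),
\]
such that the isomorphism for $N_1\otimes N_2$ is the composite of those for $N_1$ and $N_2$. The $F$-traces form a semisimple category. An $F$-stable cell $C$ over $\bc$ defines the $F$-trace
\[
[C](N)=\bigoplus_{Y\in C}\Hom(F^*Y,\,N\otimes Y).
\]
Indeed, composition identifies both $[C](F^*N\otimes M)$ and $[C](M\otimes N)$ with
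\begin{equation}\label{eq-pairs}
\bigoplus_{Y,Y'\in C}\Hom(Y,N\otimes Y')\otimes\Hom(F^*Y',M\otimes Y).
\end{equation}

\subsection{The multiplicity formula}
Each $L\in\HH$ gives a graded $G^F$-module $\chi(L)$ (see $\S$\ref{subsec-chi}). For $n=1$, $\chi^k(L_w)$ is the intersection cohomology, in degree $l(w)+k$, of the closure of the Deligne--Lusztig variety of $w$. Let ${\mathcal E}_n$ be the set of irreducible representations that occur in some $\chi(L)$. Thus ${\mathcal E}_1$ is the set of unipotent representations, and ${\mathcal E}_n$ contains every irreducible representation when $n$ is divisible enough.

\begin{proposition}[cf.\ \cite{L15, L17}]\label{pr-param}
For $\rho\in{\mathcal E}_n$ there is a largest two-sided cell $\bc=\bc(\rho)$ such that $\rho$ occurs in $\chi(L)$ for some $L\in\bc$, and it is $F$-stable. The functor
\[
Z_\rho(N)=\Hom_{G^F}(\rho,\chi^0(N)),\qquad N\in\C_\bc,
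\]
is an $F$-trace. For each $F$-stable $\bc$, the map $\rho\mapsto Z_\rho$ is a bijection from the family $\{\rho:\bc(\rho)=\bc\}$ to the set of simple $F$-traces on $\C_\bc$.
\end{proposition}

\begin{theorem}\label{th-main}
For every $\rho\in{\mathcal E}_n$,
\[
m_X(\rho)=\sum_C\dim\Hom(Z_\rho,[C]),
\]
where $C$ runs over the $F$-stable cells of $\D$ lying over $\bc(\rho)$.
\end{theorem}

\subsection{Unipotent characters of split groups}
Let $G$ be split and $n=1$. Let $\bc$ be a two-sided cell having none of the three exceptional cells of $E_7$ and $E_8$ as a factor, and let $\Gamma$ be Lusztig's finite group for $\bc$. Through the equivalence \eqref{eq-BFO} below, Proposition \ref{pr-param} labels the family of $\bc$ by the conjugacy classes of pairs $(x,\sigma)$, where $x\in\Gamma$ and $\sigma$ is an irreducible representation of $Z_\Gamma(x)$. The same equivalence turns an $F$-stable cell $C$ over $\bc$ into a semisimple category $\N_C$ with a $\Gamma$-action and a $\Gamma$-equivariant autoequivalence $F^*$. Its simple objects form a transitive $\Gamma$-set $\Omega_C$.

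\begin{theorem}\label{th-gamma}
The number $m_X(\rho_{(x,\sigma)})$ is the multiplicity of $\sigma$ in the monomial representation
\[
\bigoplus_C\ \bigoplus_{y\in\Omega_C}\Hom_{\N_C}(F^*y,\,x\cdot y)
\]
of $Z_\Gamma(x)$, where $C$ runs over the $F$-stable cells over $\bc$.
\end{theorem}

\subsection{The subsets $W(\rho)$ and $W(C)$}
For $\rho$ with $\bc(\rho)=\bc$, and an $F$-stable cell $C$ over $\bc$, define
\begin{align*}
W(\rho)&=\{L\in\bc:\ \rho\ \mbox{occurs in}\ \chi^{-a}(L)\},\\
W(C)&=\{L\in\bc:\ F^*Y[a]\ \mbox{is a summand of}\ L*Y\ \mbox{for some}\ Y\in C\}.
\end{align*}
For $n=1$ these are subsets of $W$. The first does not depend on $X$ and is known from \cite[Theorems 3.8 and 4.23]{L84}. For a symmetric space, the second is read off from the matrices of the Kazhdan--Lusztig basis elements in the canonical basis of the Lusztig--Vogan module.

Suppose that $n=1$ or that $G$ has connected centre. Then $\bc$ corresponds to a two-sided cell of a Weyl group $W'$, on which $F$ acts by a diagram automorphism. Here $W'=W$ if $n=1$. In general $W'$ is the Weyl group of the centralizer of the semisimple element of the dual group that labels the series. Let $\Gamma$ be the finite group of this cell of $W'$.

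\begin{theorem}\label{th-classical}
Assume that all irreducible factors of $W'$ are of classical type, and that $F$ preserves each factor which is not of type $A$. Then for every $\rho$ with $\bc(\rho)=\bc$,
\[
m_X(\rho)=\#\{F\mbox{-stable cells}\ C\ \mbox{over}\ \bc:\ W(\rho)\subset W(C)\}.
\]
For each $F$-stable cell $C$ over $\bc$, exactly $|\Gamma|$ members $\rho$ of the family satisfy $W(\rho)\subset W(C)$.
\end{theorem}

The hypothesis holds, for example, for all unipotent characters of simple classical groups, split or not, and for all characters of $SO_{2m+1}(\Fq)$.

\section{Review on Hecke categories}\label{sec-review}

\subsection{Notation}
We use constructible $\Q$-complexes on quotient stacks over $\overline{\mathbb F}_q$. For weights, the decomposition theorem and relative hard Lefschetz we refer to \cite{BBD, Sun}. Verdier duality is denoted by $\DD$, and Tate twists are omitted. The functors $F^*$ and $F_*$ are mutually inverse equivalences.

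\subsection{The categories $\HH$ and $\M$}\label{subsec-hecke}
Let $B$ be an $F$-stable Borel subgroup with torus quotient $T$. Let $B_n\to B$ be the pull-back of the $n$-th power map of $T$, and put $\B_n=[G/B_n]$. This is a gerbe over $\B$ with finite stabilizers. Direct image to $\B$ preserves perversity and purity, so the decomposition and hard Lefschetz theorems apply to $\B_n$ as they do to $\B$. Put
\[
{\mathcal S}=[G\backslash\B_n^2],\qquad \X=[G\backslash(\B_n\times X)],\qquad {\mathcal Z}=[G\backslash(\B_n^2\times X)],
\]
with projections $r:{\mathcal Z}\to{\mathcal S}$ and $p_1,p_2:{\mathcal Z}\to\X$.

Let $\D$ be the set of simple perverse sheaves on $\X$. Let $\W$ be that on ${\mathcal S}$, shifted so as to be perverse on each $\{b\}\times\B_n$. Both sets are finite, and their members come from local systems with finite monodromy. Let $\M$ and $\HH$ consist of the finite sums of shifts of members of $\D$ and $\W$. The action is
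\[
L*Y=p_{1*}(r^*L\otimes p_2^*Y).
\]
The same formula defines the product of $\HH$, whose unit we denote by $\delta$. Both are compatible with $F^*$. We use three standard properties, which also hold with $\W$ in place of $\D$.

\smallskip
(P1) For $Y,Y'\in\D$, the space $\Hom(Y,Y'[k])$ vanishes if $k<0$, or if $k=0$ and $Y\neq Y'$.

(P2) Let $L^t$ be the transpose of $L$, and put $L^*=(\DD L)^t$, with $\DD$ normalized to preserve $\W$. Then $L^*$ is a left and right dual of $L$. In particular there is a counit $\epsilon:L*L^*\to\delta$.

(P3) An ample equivariant line bundle on $\B$ gives natural maps $\eta_Y:Y\to Y[2]$, with $\eta_{L*Y}=\eta_L*Y$. Let $L\in\W$, $Y,Y'\in\D$ and $k\geq0$. By relative hard Lefschetz, $Y'[k]$ and $Y'[-k]$ have the same multiplicity in $L*Y$. If it is non-zero, the identity of $Y'[k]$ factors through $L*\eta_Y^k$.

\subsection{The category $\C_\bc$}
Let $\bc$ be a two-sided cell. It is stable under $L\mapsto L^*$. If $L,L',L''\in\bc$ and $L''[k]$ is a summand of $L*L'$, then $k\leq a$.

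Let $\overline\HH$ be the quotient of $\HH$ by the morphisms that factor through an object all of whose constituents are $>\bc$. Let $\C_\bc\subset\overline\HH$ consist of the sums of the $L[-a]$, $L\in\bc$. For $N,M\in\C_\bc$, let $N\otimes M$ be the summand of $N*M$ representing $\Hom_{\overline\HH}(-,N*M)$ on $\C_\bc$. Then $\C_\bc$ is a multifusion category, in which the dual of $L[-a]$ is $L^*[-a]$. We denote its unit by $\one$.

For $n=1$ these facts are in \cite{L97, BFO09}. The general case reduces to that one by \cite{LY}: each neutral block of $\HH$ is monoidally equivalent to the category with $n=1$ for an endoscopic group, and every block is a translate of a neutral block by an invertible simple object.

\subsection{The functor $\chi$}\label{subsec-chi}
By Lang's theorem, the map $f:\B_n\to{\mathcal S}$, $b\mapsto(b,Fb)$, is smooth of relative dimension $\dim B$. Put
\[
\chi(L)=H^\bullet(\B_n,f^*L),\qquad \chi_\rho(L)=\Hom_{G^F}(\rho,\chi(L)).
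\]
For $L\in\W$ the sheaf $f^*L$ is pure and perverse. Hence $\chi(L)$ is pure, satisfies hard Lefschetz for $\eta$, and is dual to $\chi(\DD L)$.

Applying $\chi$ to extensions by zero from the orbits gives the Deligne--Lusztig cohomology groups for all torus characters of order dividing $n$. These extensions lie in the triangulated category generated by $\W$. So by \cite[Corollary 7.7]{DL}, the set ${\mathcal E}_n$ contains every irreducible representation once $n$ is divisible by the orders of all finite maximal tori.

The universal homeomorphism $(b_1,b_2)\mapsto(b_2,Fb_1)$ of $\B_n^2$ gives a $G^F$-isomorphism
\begin{equation}\label{eq-rot}
\chi(F^*N*M)\cong\chi(M*N).
\end{equation}
It is natural, is multiplicative in $N$, and carries $F^*N*\eta_M$ to $\eta_{M*N}$.

\subsection{Traces and centres}\label{subsec-centre}
By Yoneda's lemma and duality, an $F$-trace is an object of $\C_\bc$ with a twisted half-braiding. We may therefore use the following standard facts on twisted centres; see \cite[$\S$9.2]{EGNO} and \cite{GNN}. The category of $F$-traces is semisimple with finitely many simple objects. For $M\in\C_\bc$, the induced trace
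\begin{equation}\label{eq-free}
I_M(N)=\bigoplus_{Y}\Hom(F^*Y\otimes M,\,N\otimes Y)
\end{equation}
satisfies $\Hom(I_M,\tau)=\tau(M)$. Here $Y$ runs over the simple objects of $\C_\bc$, and the trace structure is defined as in \eqref{eq-pairs}.

\section{The module category of a cell}\label{sec-module}

\subsection{The two-sided cell $\bc(Y)$}

\begin{lemma}\label{le-split}
Let $Y\in\D$.

1) If $Y$ is a constituent of $L*Y_1$, then $\epsilon*Y:L*L^**Y\to Y$ is a split epimorphism.

2) There is a largest two-sided cell $\bc(Y)$ such that $Y$ is a constituent of $L*Y_1$ for some $L\in\bc(Y)$ and $Y_1\in\D$.
\end{lemma}

\begin{proof}
The counit splits on $L*Y_1$ by a triangle identity, hence on each summand. This gives 1). If $Y$ is also a constituent of $L'*Y_2$, then by 1) it is a constituent of $L*L^**L'*Y_2$. All constituents of $L*L^**L'$ are $\geq L$ and $\geq L'$, which gives 2).
\end{proof}

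Since $Y\leq Y'$ implies $\bc(Y)\leq\bc(Y')$, the function $\bc(Y)$ is constant on each cell. We say that the cell {\it lies over} this value.

Fix $\bc$ and put $\D_\bc=\{Y:\bc(Y)=\bc\}$. Call $Y\in\D$ {\it high} if $\bc(Y)\not\leq\bc$. Let $\overline\M$ be the quotient of $\M$ by the morphisms that factor through sums of shifts of high objects. Such sums are stable under $\HH$, and they include $L*Y$ for all $L>\bc$. Thus $\overline\HH$ acts on $\overline\M$, and the adjunctions of (P2) hold in $\overline\M$. For $L\in\bc$, every constituent of $L*Y$ is high or lies in $\D_\bc$.

\begin{lemma}\label{le-bound}
If $L\in\bc$, $Y\in\D$, $Y'\in\D_\bc$, and $Y'[b]$ is a summand of $L*Y$, then $|b|\leq a$.
\end{lemma}

\begin{proof}
By (P3) it suffices to treat the largest $b$ that occurs for any such $L,Y,Y'$. By adjunction there is a non-zero map $L^**Y'[b]\to Y$ in $\overline\M$. By (P1) and (P3), $L^**Y'$ then has a summand $Y''[k]$ with $Y''\in\D_\bc$ and $k\geq b$. So $Y''[k+b]$ is a summand of $(L^**L)*Y$. Decomposing $L^**L$ first gives $k+b\leq a+b$. Hence $b\leq a$.
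\end{proof}

\subsection{The truncated action}
Let $\M_\bc\subset\overline\M$ be the semisimple category of sums of members of $\D_\bc$. For $N\in\C_\bc$ and $Y\in\M_\bc$, Lemma \ref{le-bound} shows that in $\overline\M$
\[
N*Y\cong(N\otimes Y)\oplus\bigoplus_iY_i[-j_i],\qquad N\otimes Y\in\M_\bc,\quad j_i>0.
\]
By (P1), $N\otimes Y$ represents $\Hom_{\overline\M}(-,N*Y)$ on $\M_\bc$. Both $(N\otimes M)\otimes Y$ and $N\otimes(M\otimes Y)$ represent $\Hom_{\overline\M}(-,N*M*Y)$. This gives an associativity constraint, whose pentagon identity is inherited from $*$.

\begin{proposition}\label{pr-module}
$\M_\bc$ is a module category over $\C_\bc$. Its indecomposable summands correspond to the cells lying over $\bc$.
\end{proposition}

\begin{proof}
By (P2), (P3) and Lemma \ref{le-bound}, multiplicities satisfy
\begin{equation}\label{eq-sym}
[\,L[-a]\otimes Y:Y'\,]=[\,L^*[-a]\otimes Y':Y\,].
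\end{equation}

We also need the following observation. Suppose that the identity of a shift of $Y'\in\D_\bc$ factors through $M*\eta^a_Y$, where $Y\in\M$ and all constituents of $M$ are $\geq\bc$. Then $Y'[a]$ is a summand of $L*Y_1$ for some constituents $L\in\bc$ of $M$ and $Y_1$ of $Y$. Indeed, $M*\eta_Y^a$ is a direct sum of shifts of maps $L*\eta^a_{Y_1}$. One of these has a matrix entry that is an isomorphism between shifts of $Y'$. So $Y'$ occurs in $L*Y_1$ with two shifts differing by $2a$, and Lemma \ref{le-bound} applies.

Let $Y'\in\D_\bc$ be a constituent of $L*Y$ with $L\in\bc$. Since $\one$ is the unit of $\C_\bc$, (P3) shows that the identity of $L$ factors through $\one*\eta_L^a$. So the identity of $L*Y$ factors through $\one*\eta^a_{L*Y}$. By the observation, $Y'$ occurs in $\one\otimes Y_1$ for some $Y_1\in\D_\bc$.

The matrix $e$ of $\one\otimes-$ therefore has no zero row. It is idempotent, has non-negative integer entries, and is symmetric by \eqref{eq-sym}. From $e_{ii}=\sum_je_{ij}^2$ we conclude that $e$ is the identity matrix. Thus $\one\otimes-$ is an equivalence, and $\M_\bc$ is a module category.

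Finally, let $Y,Y'\in\D_\bc$, with $Y'$ a constituent of $M*Y$. The identity of $Y$ factors through $\one*\eta_Y^a$, so that of $M*Y$ factors through $(M*\one)*\eta^a_Y$. By the observation, $Y'$ occurs in $N\otimes Y$ for some $N\in\C_\bc$. Conversely, if $Y'$ occurs in $N\otimes Y$, then $Y$ and $Y'$ lie in one cell by \eqref{eq-sym}.
\end{proof}

\section{Traces of cohomological correspondences}\label{sec-trace}

For $L\in\HH$ put
\[
E(L)=\bigoplus_{Y\in\D}\Hom(F^*Y,L*Y),\qquad T_X(L)=\bigl(\chi^0(L)\otimes\Q[X^F]\bigr)^{G^F}.
\]
In this section we present $T_X(L)$ as a quotient of $E(L)$.

\subsection{The map $\tr$}
Let $\Delta:\X\to\X^2$ be the diagonal and put $A=\Delta_!\Q$. A complex $\K$ on $\X^2$ acts on sheaves by $\K\star Y={\rm pr}_{1*}(\K\otimes^!{\rm pr}_2^!Y)$, where $\otimes^!$ is the Verdier dual of the tensor product. By adjunction,
\begin{equation}\label{eq-adj}
\begin{split}
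\Hom(Y,\K\star Y')&=\Hom(Y\boxtimes\DD Y',\K),\\
\Hom(Y',Y)&=\Hom(A,Y\boxtimes\DD Y').
\end{split}
\end{equation}
Let $\gamma_Y:A\to Y\boxtimes\DD Y$ correspond to the identity. A map $e:Y'\to Y$ then corresponds to
\begin{equation}\label{eq-coev}
(e\boxtimes1)\gamma_{Y'}=(1\boxtimes\DD e)\gamma_Y.
\end{equation}
For $u:Y\to\K\star Y$, define $\tr(u)=u\gamma_Y\in\Hom(A,\K)$.

We apply this to
\[
\K_L=(Fp_1,p_2)_*\,r^!L[-2\dim B].
\]
The map $(r,p_2):{\mathcal Z}\to{\mathcal S}\times\X$ is smooth of relative dimension $\dim B$, so $\K_L\star Y=F_*(L*Y)$. By Lang's theorem, the fibre product of $(Fp_1,p_2)$ with $\Delta$ is $[G^F\backslash(\B_n\times X^F)]$, and its map to ${\mathcal S}$ is induced by $f$. Since $f^!=f^*[2\dim B]$, base change gives $\Hom(A,\K_L)=T_X(L)$. We obtain a map
\[
\tr:\ E(L)\longrightarrow T_X(L),
\]
natural in $L$. By \eqref{eq-coev} it kills the {\it commutators}
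\begin{equation}\label{eq-comm}
u\circ F^*e-(-1)^j\bigl((L*e)\circ u\bigr)[-j],
\end{equation}
where $Y,Y'\in\D$, $e:Y'\to Y[j]$ and $u:F^*Y[j]\to L*Y'$.

\begin{lemma}\label{le-rot}
Let $u_1:Y\to N*Y'$ and $u_2:F^*Y'\to M*Y$. The traces of the two composites
\[
F^*Y\to F^*N*M*Y\qquad\mbox{and}\qquad F^*Y'\to M*N*Y'
\]
correspond under \eqref{eq-rot}.
\end{lemma}

\begin{proof}
This is the symmetry of the Lefschetz--Verdier pairing (cf.\ \cite{LZ}). Let $\K=(p_1,p_2)_*r^!N[-2\dim B]$ and $\K'=\K_M$. The two convolutions of these kernels are $\K_{F^*N*M}$ and $\K_{M*N}$.

Under \eqref{eq-adj}, the first composite is obtained from
\[
u_1\boxtimes u_2:\ Y\boxtimes\DD Y'\boxtimes Y'\boxtimes\DD Y\longrightarrow\K\boxtimes\K'
\]
by precomposing with $\gamma_{Y'}$ in the inner factors. Its trace is obtained by further precomposing with $\gamma_Y$ in the outer factors. For the second composite the two steps occur in the opposite order. So both traces are the same class in $H^0(\X^2,\K\otimes^!\K'^t)$.

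By base change and Lang's theorem, this group is computed on pairs $(b_1,b_2)\in\B_n^2$ and points of $X^F$. Its two identifications, with $T_X(F^*N*M)$ and $T_X(M*N)$, use the triples $(b_1,b_2,Fb_1)$ and $(b_2,Fb_1,Fb_2)$. They therefore differ by \eqref{eq-rot}.
\end{proof}

\subsection{Weights}
Choose a finite extension of $\Fq$ over which the members of $\D$ and $\W$ are defined. Give them and their shifts structures that are pure of weight $0$. Frobenius then acts on the geometric $\Hom$ spaces, and we write $\Hom_0$ for the part of weight $0$. This is a cohomological functor of each mixed variable.

If $A'$ has weights $\leq i$ and $\K$ has weights $\geq j$, then $\Hom(A',\K)$ has weights $\geq j-i$ \cite[5.1.15]{BBD}. Note that $A$ has weights $\leq0$, that $\K_L$ has weights $\geq0$, and that $T_X(L)$ is pure of weight $0$.

\begin{lemma}\label{le-weights}
Let $A'$ be a bounded mixed complex on $\X^2$ of weights $\leq0$, and let $S_i$ be the weight $i$ quotient of $\pH^i(A')$.

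1) Some element of $\Hom_0(A',S_i[-i])$ induces the projection $\pH^i(A')\to S_i$.

2) If $\K$ has weights $\geq0$, every element of $\Hom_0(A',\K)$ factors through a semisimple complex.
\end{lemma}

\begin{proof}
For 1), replace $A'$ by ${}^p\tau_{\geq i}A'$. The obstruction to extending the projection from $\pH^i(A')[-i]$ to $A'$ lies in $\Hom_0({}^p\tau_{>i}A'[-1],S_i[-i])$. This vanishes because the first argument has weights $\leq-1$.

For 2), let $i$ be the lowest perverse degree of $A'$, and let $\xi\in\Hom_0(A',\K)$. For the same reason, the restriction of $\xi$ to $\pH^i(A')[-i]$ comes from $\Hom_0(S_i[-i],\K)$. By 1), we may subtract from $\xi$ a map through $S_i[-i]$ so that the remainder comes from $\Hom_0({}^p\tau_{>i}A',\K)$. Since $S_i$ is geometrically semisimple, induction on the perverse amplitude completes the proof.
\end{proof}

\begin{proposition}\label{pr-presentation}
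The map $\tr:E(L)\to T_X(L)$ is surjective. Its kernel is spanned by the commutators and the elements of positive weight.
\end{proposition}

\begin{proof}
Put $P=\bigoplus_{Y\in\D}Y\boxtimes\DD Y$ and $\gamma=(\gamma_Y):A\to P$. Then $E(L)=\Hom(P,\K_L)$ and $\tr(u)=u\gamma$. The simple perverse sheaves on $\X^2$ are the $Y\boxtimes\DD Y'$ with $Y,Y'\in\D$. By \eqref{eq-adj} and \eqref{eq-coev}, every map from $A$ to a semisimple complex factors through $\gamma$. As $T_X(L)$ has weight $0$, surjectivity follows from 2) of Lemma \ref{le-weights}.

Likewise, 1) of Lemma \ref{le-weights} shows that the kernel of $\pH^i(\gamma)$ has weights $<i$. Hence the cone $A'$ of $\gamma$ has weights $\leq0$.

The kernel of $\tr$ is Frobenius-stable and contains all elements of positive weight. Let $u$ be an element of it of weight $0$. Then $u$ comes from $\Hom_0(A',\K_L)$. So $u=u'g$, where $g:P\to S$ has semisimple target and $g\gamma=0$.

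Consider the component of $g$ in a summand $Y[k]\boxtimes\DD Y'$ of $S$. By the K\"unneth formula it is a sum of maps $e\boxtimes\DD e'$, with $e:Y''\to Y$ and $e':Y'\to Y''$ homogeneous. Modulo commutators, formed with this summand in place of $\K_L$, we can move each $e'$ to the first factor. The component then becomes a single map $e''\boxtimes1$ on $Y'\boxtimes\DD Y'$, and $g\gamma=0$ forces $e''=0$ by \eqref{eq-adj}. Composing with $u'$ shows that $u$ is a sum of commutators.
\end{proof}

\section{Proof of Theorem \ref{th-main}}\label{sec-proof}

\subsection{The lowest degree}
Fix a two-sided cell $\bc$, and let $L\in\HH$ have all constituents $\geq\bc$. Let $\overline\chi(L)$ be the quotient of $\chi(L)$ by the images of $\chi(L'[k])$ under all morphisms $L'[k]\to L$ with $L'>\bc$. Let
\[
\overline T_X(L)=\bigl(\overline\chi^{\,0}(L)\otimes\Q[X^F]\bigr)^{G^F}
\]
be the corresponding quotient of $T_X(L)$.

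\begin{proposition}\label{pr-lowest}
1) Let $L\in\bc$. If $\overline T_X(L[k])\neq0$, then $\bc$ is $F$-stable, $\D_\bc\neq\emptyset$, and $k\geq-a$.

2) If $\bc$ is $F$-stable and $N\in\C_\bc$, then $\tr$ induces an isomorphism
\[
\bigoplus_{Y\in\D_\bc}\Hom(F^*Y,N\otimes Y)\longrightarrow\overline T_X(N).
\]
\end{proposition}

\begin{proof}
1) Let $u:F^*Y\to L[k]*Y$, and call $u$ negligible if its trace vanishes in $\overline T_X(L[k])$.

Suppose that $Y$ is high. By Lemma \ref{le-split}, $\epsilon*Y$ splits for the counit of some $M\not\leq\bc$. So $u$ comes from $E(L[k]*M*M^*)$. If instead $F^*Y$ is high, then $\epsilon*F^*Y$ splits, and by naturality $u$ comes from $E(M*M^**L[k])$. The constituents of both products are $>\bc$, so in either case $u$ is negligible.

Next suppose that $u$ factors through a shift of $F^*Y'$. By \eqref{eq-comm}, it has the same trace as a map $F^*Y'\to L[k]*Y'$. Thus maps that vanish in $\overline\M$ are negligible. Moreover, by decomposing $L*Y$, we see from Proposition \ref{pr-presentation} that $\overline T_X(L[k])$ is spanned by the traces of the spaces
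\[
\Hom_{\overline\M}(F^*Y',L[k]*Y'),\qquad F^*Y'\in\D_\bc,\quad Y'\ \mbox{not high}.
\]
For such a $Y'$ one has $F_*\bc\leq\bc$, and hence $F_*\bc=\bc$ since $F$ permutes the two-sided cells. These spaces vanish for $k<-a$ by Lemma \ref{le-bound} and (P1).

2) We have just seen that the map is surjective. Let $\pi$ be the projection from $E(N)$ onto the source of the map, which is zero on the summands with $Y\notin\D_\bc$. It suffices to show that $\pi$ factors through $\overline T_X(N)$.

For $Y\in\D_\bc$, the space
\[
\Hom(F^*Y,N\otimes Y)=\Hom(F^*Y,\pH^0(N*Y))
\]
has weight $0$. So $\pi$ kills the elements of positive weight. In a commutator \eqref{eq-comm} with $j\leq0$, the map $e$ is zero or a scalar, and the commutator vanishes. If $j>0$, then $u:F^*Y[j]\to N*Y'$ vanishes in $\overline\M$ by Lemma \ref{le-bound}, so $\pi$ kills both terms. By Proposition \ref{pr-presentation}, $\pi$ factors through $T_X(N)$.

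Finally, if $L'>\bc$ then all constituents of $L'*Y$ are high, so $\pi$ kills the image of $E(L'[k])$. This space maps onto $T_X(L'[k])$, again by Proposition \ref{pr-presentation}.
\end{proof}

\subsection{The group as a spherical variety}
We apply the above to $G\times G$ acting on $X=G$. Here $\Q[X^F]=\bigoplus\rho^*\otimes\rho$, the category $\M$ is $\HH$, and $(L\boxtimes L')*Y=L*Y*L'^t$. The set $\D_{\bc\times\bc'}$ is empty unless $\bc'=\bc^t$. In that case $\M_{\bc\times\bc'}$ is $\C_\bc$, with the action $N\otimes Y\otimes N'^t$. The K\"unneth formula gives $\overline\chi(L\boxtimes L')=\overline\chi(L)\otimes\overline\chi(L')$.

\begin{lemma}\label{le-family}
For $\rho\in{\mathcal E}_n$, the cell $\bc=\bc(\rho)$ exists and is $F$-stable. It is the only two-sided cell for which $\rho$ occurs in the quotient $\overline\chi$. One has $\chi^k_\rho(L)=0$ for $L\in\bc$ and $k<-a$, while $\chi_\rho^{-a}(L)\neq0$ for some $L\in\bc$.
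\end{lemma}

\begin{proof}
Let $\bc$ be maximal such that $\chi_\rho(L)\neq0$ for some $L\in\bc$. Then $\chi$ and $\overline\chi$ have the same $\rho$-part on $\bc$. The identity of $L$ factors through $\one*\eta_L^a$, so this operator is non-zero on $\chi_\rho(\one*L)$. By \eqref{eq-rot}, $\eta^a$ is non-zero on $\chi_\rho(L*F_*\one)$. It is then non-zero on $\chi_\rho(L_0)$ for some constituent $L_0$, and $L_0\in\bc$ by maximality. By hard Lefschetz, $\chi_\rho^k(L_0)\neq0$ for some $k\leq-a$.

In the same way, $\rho^*$ occurs in $\overline\chi^{\,k'}(L')$ for some two-sided cell $\bc'$, some $L'\in\bc'$, and some $k'\leq-a(\bc')$.

Now suppose that $\rho$ occurs in $\overline\chi^{\,k_1}(L_1)$, with $L_1$ in any two-sided cell $\bc_1$. Then $\overline T_G((L_1\boxtimes L')[k_1+k'])\neq0$. By 1) of Proposition \ref{pr-lowest}, $\bc_1=\bc'^t$, this cell is $F$-stable, and $k_1\geq-a(\bc_1)$. All the assertions follow.
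\end{proof}

\subsection{Completion of the proof}
Let $\bc$ be $F$-stable and $\bc(\rho)=\bc$. By Lemma \ref{le-family},
\[
Z_\rho(N\otimes M)=\chi^0_\rho(N*M),\qquad N,M\in\C_\bc.
\]
So \eqref{eq-rot} makes $Z_\rho$ an $F$-trace, and it is non-zero. Since $\Q[X^F]$ is self-dual, the same lemma gives
\[
\overline T_X(N)=\bigoplus_{\bc(\rho)=\bc}Z_\rho(N)^{\oplus m_X(\rho)}.
\]
The isomorphism in 2) of Proposition \ref{pr-lowest} respects the trace structures, by \eqref{eq-pairs} and Lemma \ref{le-rot}. By Proposition \ref{pr-module}, only $F$-stable cells contribute to its source. We conclude that
\begin{equation}\label{eq-main}
\bigoplus_{\bc(\rho)=\bc}Z_\rho^{\oplus m_X(\rho)}\cong\bigoplus_C\,[C]
\end{equation}
as $F$-traces, where $C$ runs over the $F$-stable cells over $\bc$.

It remains to prove the last sentence of Proposition \ref{pr-param}. Take \eqref{eq-main} for $X=G$, and fix the second variable to be $(\DD L)[-a]$, where $L\in\bc$. Put $M=L[-a]$. The right side becomes the trace $I_M$ of \eqref{eq-free}. Duality and hard Lefschetz give $\dim\chi^{-a}_{\rho^*}(\DD L)=\dim Z_\rho(M)$. Therefore
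\[
\bigoplus_{\bc(\rho)=\bc}Z_\rho^{\oplus\dim Z_\rho(M)}\cong I_M\cong\bigoplus_\tau\tau^{\oplus\dim\tau(M)},
\]
where $\tau$ runs over the simple $F$-traces. In particular, every $\tau$ occurs in some $Z_\rho$.

For a trace $\tau$, let $d(\tau)$ be the sum of its dimensions on the simple objects. Applying $d$ and summing over $M$ gives
\[
\sum_\rho d(Z_\rho)^2=\sum_\tau d(\tau)^2.
\]
Since each $Z_\rho$ is non-zero and each $\tau$ occurs, the $Z_\rho$ must be simple and pairwise distinct. This proves Proposition \ref{pr-param}, and Theorem \ref{th-main} now follows from \eqref{eq-main}. \qed

\section{Explicit forms of the multiplicity formula}\label{sec-explicit}

\subsection{Review on families}\label{subsec-families}
Let $\bc$ be as in Theorem \ref{th-gamma} or Theorem \ref{th-classical}. Lusztig \cite{L87} attached a subgroup $H_i\subset\Gamma$ to each left cell in $\bc$. By \cite{BFO09}, together with \cite{LY} when $n>1$, there is a monoidal equivalence
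\begin{equation}\label{eq-BFO}
\C_\bc\simeq\Coh_\Gamma(\Pi\times\Pi),\qquad \Pi=\bigsqcup_i\Gamma/H_i,
\end{equation}
with the category of equivariant vector bundles under convolution.

In classical types, $\Gamma$ is an elementary abelian $2$-group. The simple objects of the centre of $\C_\bc$ form the ${\mathbb F}_2$-vector space $V=\Gamma\times\widehat\Gamma$, which carries the quadratic form $Q$ given by $(-1)^{Q(x,\sigma)}=\sigma(x)$. Put $\Lambda_i=H_i\times H_i^\perp$. The set $\bigcup\Lambda_i$ parametrizes the irreducible representations of the Weyl group in the family.

This set has the following description \cite[4.5, 4.6]{L84}, \cite{L87}. For an irreducible Weyl group, $V$ is the space of subsets of even size of $\{0,1,\ldots,2d\}$. The subspaces $\Gamma$ and $\widehat\Gamma$ are spanned by the pairs $\{j-1,j\}$, with $j$ of one parity for each. The set $\bigcup\Lambda_i$ consists of the {\it balanced} subsets, those with as many even as odd elements. Consequently
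\[
Q(S)=\tfrac12\bigl(|S_{\rm even}|-|S_{\rm odd}|\bigr)\bmod2,
\]
with polar form $|S\cap S'|\bmod 2$. For a product of Weyl groups, $V$ is the orthogonal sum of such spaces, and a vector is balanced if all its components are.

\subsection{Proof of Theorem \ref{th-gamma}}\label{subsec-gamma}
For $G$ split and $n=1$, equivariant cohomology identifies $\HH$ with the category of Soergel bimodules. The functor $F^*$ becomes the twist by the ring automorphism that multiplies degree $k$ by $q^{k/2}$. The same scaling of the bimodules shows that $F^*$ is monoidally isomorphic to the identity of $\C_\bc$.

The category $\C_\bc$ and the category ${\rm Vec}_\Gamma$ of $\Gamma$-graded vector spaces are both corners of the indecomposable multifusion category $\Coh_\Gamma((\Pi\sqcup\Gamma)^2)$. Restriction to a non-zero corner is an equivalence on module categories and on traces, and it commutes with the construction $C\mapsto[C]$. This defines $\N_C$ and lets us replace $\C_\bc$ by ${\rm Vec}_\Gamma$.

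A trace on ${\rm Vec}_\Gamma$ is a conjugation-equivariant vector bundle on $\Gamma$, so the simple traces are the pairs $(x,\sigma)$. The fibre of $[C]$ at $x$ is $\bigoplus_y\Hom(F^*y,x\cdot y)$. Theorem \ref{th-main} now gives the result. \qed

\subsection{Lagrangian subspaces}
A subspace $\Lambda\subset V$ is {\it Lagrangian} if $\Lambda=\Lambda^\perp$ and $Q$ vanishes on it.

\begin{lemma}\label{le-span}
Every Lagrangian subspace $\Lambda\subset V$ is spanned by its balanced vectors.
\end{lemma}

\begin{proof}
We use induction on $\dim V$. In a non-zero component of $V$, take $e=\{0,1\}$ and $e'=\{1,2\}$. Then $e^\perp=\langle e\rangle\oplus V'$, where $V'$ consists of the vectors disjoint from $e$ and is a smaller space of the same kind. The projection of $\Lambda\cap e^\perp$ to $V'$ is Lagrangian, so it is spanned by balanced vectors. The vector $e$ is balanced, and so is every lift to $e^\perp$ of a balanced vector of $V'$. Hence $\Lambda\cap e^\perp$ is spanned by balanced vectors, and the same holds for $\Lambda\cap e'^\perp$.

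If these two subspaces do not span $\Lambda$, they are the same hyperplane of $\Lambda$. Then $e+e'=\{0,2\}$ lies in $\Lambda^\perp=\Lambda$. This is impossible, because $Q(\{0,2\})=1$.
\end{proof}

\subsection{Proof of Theorem \ref{th-classical}}
We first remove the twist. A diagram automorphism of an irreducible root system fixes every Weyl group representation in a stable family \cite[4.17]{L84}. Families in type $A$ have one member. By our hypothesis, $F$ therefore fixes $\bigcup\Lambda_i$ pointwise, and so it acts trivially on $V$.

The group of invertible bimodule categories over ${\rm Vec}_\Gamma$, and hence over $\C_\bc$, is $O(V,Q)$ \cite[Corollary 1.2]{ENO}. It follows that $F^*\cong J\otimes-\otimes J^{-1}$ for an invertible object $J\in\C_\bc$. Replace each trace $\tau$ by $\tau(J\otimes-)$, and replace $F^*$ on $\M_\bc$ by $J^{-1}\otimes F^*$. This applies one permutation of $\bc$ to all the sets $W(\rho)$ and $W(C)$. So we may assume that $F^*$ is the identity of $\C_\bc$. The simple traces are then the elements of $V$, as in $\S$\ref{subsec-gamma}.

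Let $C$ be an $F$-stable cell over $\bc$, and write $\Omega_C=\Gamma/H$. The action of $H$ on a simple object gives a $2$-cocycle, whose commutator is an alternating bicharacter $\beta$ of $H$. The functor $F^*$ acts on $\Omega_C$ as translation by some $x_0$. The fibre of $[C]$ at $x$ vanishes unless $x=x_0h$ with $h\in H$. In that case it is induced from the character $\xi\,\beta(h,\cdot)$ of $H$, where $\xi$ does not depend on $h$. Thus $[C]$ is the sum, without repetitions, of the elements of one coset $v+\Lambda$ of the Lagrangian subspace
\[
\Lambda=\{(h,\sigma):\ h\in H,\ \sigma|_H=\beta(h,\cdot)\}.
\]
This coset has $|\Gamma|$ elements.

Now let $M$ be a simple object of $\Coh_\Gamma(\Gamma/H_i\times\Gamma/H_j)$. If $i\neq j$, then $I_M=0$. If $i=j$, then $M$ is invertible in its corner because $\Gamma$ is abelian. The same computation, with trivial cocycle, shows that $I_M$ is the sum over a coset of $\Lambda_i$. Every coset arises in this way, since a simple trace is non-zero on each corner.

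By $\S$\ref{subsec-centre}, $M[a]\in W(\rho)$ if and only if the coset of $M$ contains $Z_\rho$. Likewise, $M[a]\in W(C)$ if and only if that coset meets $v+\Lambda$. Hence
\[
W(\rho)\subset W(C)\quad\mbox{iff}\quad Z_\rho-v\in\bigcap_i(\Lambda+\Lambda_i)=\Bigl(\sum_i\Lambda\cap\Lambda_i\Bigr)^\perp.
\]
By Lemma \ref{le-span}, the last space is $\Lambda$. So $\dim\Hom(Z_\rho,[C])$ is $1$ if $W(\rho)\subset W(C)$ and is $0$ otherwise. Theorem \ref{th-main} completes the proof. \qed

\section{Examples}\label{sec-examples}

In both examples $n=1$. The multiplicities in them are known and serve as checks.

\subsection{The Steinberg character}
Let $\bc=\{1\}$, so that $a=0$ and $\C_\bc$ is the category of vector spaces. The set $\D_\bc$ consists of the $Y$ that are not constituents of $L_s*Y'$ for any simple reflection $s$. By Theorem \ref{th-main}, the multiplicity of the Steinberg character is the number of such $Y$ fixed by $F$.

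Take $G=SL_2$ with $q$ odd, and let $K$ be a maximal torus. Then $\D_\bc$ consists of the two closed orbits and the non-trivial local system on the open orbit. The multiplicity is $3$ if $K$ is split. It is $1$ otherwise, since $F$ then exchanges the closed orbits.

\subsection{An example with a cuspidal constituent}
Let $G=Sp_4$ with $q$ odd, and let $K$ be an $F$-stable conjugate of $SL_2\times SL_2$. There are four $K$-orbits in $\B$, all with connected stabilizers. Let $Y_0,Y_0'$ correspond to the closed orbits, $Y_1$ to the next one, and $Y_2$ to the open one. For a suitable naming $s,t$ of the simple reflections,
\[
L_s*Y_0=L_s*Y_0'=Y_1,\qquad L_t*Y_1=Y_2\oplus Y_0\oplus Y_0'.
\]
In all remaining cases $L_s$ or $L_t$ sends $Y$ to $Y[1]\oplus Y[-1]$.

The two-sided cell $\bc=\{s,t,st,ts,sts,tst\}$ has $a=1$, and $C=\{Y_0,Y_0',Y_1\}$ is the only cell over it. In the truncated action, $s$ and $sts$ fix $Y_1$, the element $t$ fixes $Y_0$ and $Y_0'$, and $tst$ exchanges them. The four characters of the family have the sets
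\[
\begin{array}{c|cccc}
\rho&\rho_0&\rho_s&\rho_t&\theta_{10}\\ \hline
W(\rho)&\{s,t\}&\{s,tst\}&\{sts,t\}&\{sts,tst\}
\end{array}
\]
Here $\rho_0$ is special, $\rho_s$ and $\rho_t$ have degree $q(q^2+1)/2$, and $\theta_{10}$ is cuspidal.

If $K^F=SL_2(\Fq)^2$, then $F$ fixes every orbit and $W(C)=\{s,sts,t\}$. The family contributes $\rho_0+\rho_t$ to $\Q[G^F/K^F]$. If $K^F=SL_2({\mathbb F}_{q^2})$, then $F$ exchanges the closed orbits and $W(C)=\{s,sts,tst\}$. The family contributes $\rho_s+\theta_{10}$.

\end{document}
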